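\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\Hp{\mathbb{H}} \def\disk{\mathbb{D}}
\def\Fc{\mathcal{F}} \def\Hc{\mathcal{H}} \def\Mc{\mathcal{M}}
\def\Ec{\mathcal{E}} \def\Oc{\mathcal{O}}
\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\da{\delta}
\def\la{\lambda} \def\ta{\theta} \def\om{\omega} \def\si{\sigma}
\def\eps{\varepsilon} \def\vp{\varphi}
\def\ol{\overline} \def\wt{\widetilde} \def\wh{\widehat}
\def\sm{\setminus}
\def\Re{\operatorname{Re}} \def\Im{\operatorname{Im}}
\def\bd{\mathrm{Bd}} \def\phd{\mathrm{PHD}}
\def\le{\leqslant} \def\ge{\geqslant}

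\begin{document}
\title[Holes in the closed Principal Hyperbolic Domain]
{Holes in the closure of the Principal Hyperbolic Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every degree $d\ge 4$, the closure of the Principal
Hyperbolic Domain is not simply connected. Its homology has infinite
rank in all dimensions from $1$ to $(d-2)/2$.
\end{abstract}

\maketitle

\section{Introduction}

Given a complex polynomial $f$, write $K(f)$ for its filled Julia set,
$J(f)$ for its Julia set, and $[f]$ for its affine conjugacy class.
The classes of degree $d$ polynomials with connected Julia sets form
the \emph{connectedness locus} $\Mc_d$. It contains the
\emph{Principal Hyperbolic Domain} $\phd_d$, which consists of all
$[f]$ such that the immediate basin of some attracting fixed point of
$f$ contains every critical point. For these polynomials $J(f)$ is a
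Jordan curve. The set $\ol\phd_2$ is the closed disk bounded by the
Main Cardioid, and the Mandelbrot set retracts onto it by collapsing
the limbs.

Blokh, Oversteegen, Ptacek and Timorin \cite{BOPT14} asked what
replaces this picture in higher degrees. They proved that a polynomial
with class in $\ol\phd_d$ has a non-repelling fixed point, has no
repelling periodic cutpoints in its Julia set, and has at most one
non-repelling periodic point with multiplier other than $1$. For $d=3$
these conditions define the \emph{Main Cubioid}, which they
conjectured to equal $\ol\phd_3$; see also \cite{PT09,BOPT16,BOPT18}.
In arbitrary degree, Luo \cite{Luo21} found all Hubbard trees of
geometrically finite polynomials in $\bd(\phd_d)$. He also showed
that, for $d\ge 4$, the domain bumps into itself, so that its closure
is not a manifold with boundary. Rigidity of boundary maps, the
Hausdorff dimension of the boundary and the density of cusps are
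studied in \cite{CWY25a,CWY25b,GWW25,GPW26}.

These results leave open the global topology of $\ol\phd_d$. One may
expect it to be trivial. Indeed, in the space of monic centered
polynomials, the Principal Hyperbolic Domain is an open cell
\cite{Mil12}, and the connectedness locus is \emph{cellular}, i.e., a
nested intersection of closed balls \cite{BrHu88,Lav89}. Our main
result says that the set lying between these two has infinitely many
holes.

\begin{thmA}
Let $d\ge 4$ and $1\le k\le (d-2)/2$. Then the singular homology group
$H_k(\ol\phd_d;\Z)$ and the \v Cech cohomology group
$\check H^k(\ol\phd_d;\Z)$ have infinite rank.

More precisely, there are classes $u_q\in\check H^1(\ol\phd_d;\Z)$
indexed by the primes $q\ge 5$, and continuous maps $T_P$ from the
$k$-torus to $\bd(\phd_d)$ indexed by the $k$-element sets $P$ of such
primes, with the following property. For $k$-element sets $P$ and $Q$,
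the pullback of the cup product $\prod_{q\in Q}u_q$ under $T_P$ is
non-zero if and only if $P=Q$.
\end{thmA}

Thus, for $d\ge 4$, the continuum $\ol\phd_d$ is neither simply
connected nor cell-like. It is not a retract of $\Mc_d$ either
(Corollary~\ref{c:final}). The proof requires three critical points,
and it says nothing about the cubic conjecture. We do not know whether
the range of $k$ in Theorem A is optimal.

The classes $u_q$ come from a new necessary condition for membership in
$\ol\phd_d$. To state it, let $\si_d$ be multiplication by $d$ on
$\R/\Z$.

\begin{dfn}[Multipliers of angles]\label{d:mult}
Let $\ta$ be an angle of period $p$ under $\si_d$. It is
\emph{rotational} if $\si_d$ preserves the cyclic order on its orbit,
and \emph{non-rotational} otherwise. If $f$ is a monic polynomial of
degree $d$ with connected Julia set, and the external ray $R_f(\ta)$
lands at $x$, set $\la_\ta(f)=(f^{\circ p})'(x)$.
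\end{dfn}

Denote by $\Hc$ the set of all monic polynomials with classes in
$\phd_d$. Its closure $\ol\Hc$ consists of all monic polynomials with
classes in $\ol\phd_d$.

\begin{thmB}
For every periodic angle $\ta$, the function $\la_\ta$ is continuous on
$\ol\Hc$. If $\ta$ is non-rotational, then there is $M_\ta>0$ such that
$\la_\ta(\ol\Hc)$ is disjoint from the round disk
$$
\Oc_\ta=\Big\{\la\ne 1\ \Big|\ \Re\frac1{\la-1}>M_\ta\Big\}.
$$
\end{thmB}

The Yoccoz inequality confines $\log\la_\ta$ to a disk tangent to the
imaginary axis at $0$. Theorem B removes a smaller disk tangent at the
same point. What remains is a crescent whose two tips are joined, and
the next theorem provides loops which go around it. Let $\Hp$ be the
upper half-plane. For $\da>0$, set $\Pi_\da=\{\tau\mid\Im\tau\ge\da\}$,
and let $\wh\Pi_\da=\Pi_\da\cup\{\infty\}$. This is a closed disk in
the Riemann sphere.

\begin{thmC}
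Let $d=D+2k$ with $D\ge 2$, $k\ge 1$, and let $p_1,\dots,p_k\ge 5$ be
distinct primes. There is a holomorphic family $f_\tau$,
$\tau\in\Hp^k$, of pairwise quasiconformally conjugate monic
polynomials of degree $d$, each with a super-attracting fixed point and
with cycles of multiplier $1$ and periods $p_1,\dots,p_k$, such that
the following holds.
\begin{enumerate}
\item If $\Im\tau_j\le\pi/(p_j\log D)$ for all $j$, then
$[f_\tau]\in\bd(\phd_d)$. If $\max_j\Im\tau_j$ is sufficiently large,
then $[f_\tau]\notin\ol\phd_d$.
\item For every $\da>0$, the map $\tau\mapsto f_\tau$ extends
continuously from $\Pi_\da^k$ to the closed polydisk $\wh\Pi_\da^k$.
\end{enumerate}
\end{thmC}

The tori of Theorem A are the distinguished boundaries of these
polydisks for small $\da$. By part (1), for $d\ge 4$, the set
$\ol\phd_d$ cannot be described in terms of topological dynamics and
multipliers of non-repelling cycles, which are the terms used to define
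the Main Cubioid. It is known that closures of hyperbolic components
need not be invariant under quasiconformal deformations, see
\cite{Tan06} and the introduction of \cite{Luo21}. The point of
Theorem C is that the maps outside $\ol\phd_d$ are encircled by maps in
$\ol\phd_d$.

The closest earlier argument is that of Luo \cite{Luo21}, who tells two
accesses to a parabolic polynomial apart by the sign of the imaginary
part of a multiplier. These signs correspond to the two tips of our
crescent. His statement is local. To make it global, we have to keep a
cycle away from the attracting fixed point throughout $\ol\phd_d$, and
this is what non-rotational angles achieve.

\medskip

{\footnotesize \emph{Notation:} $\ol A$ and $\bd(A)$ are the closure
and the boundary of $A$, and $f^{\circ n}$ is the $n$-th iterate of
$f$. Periods are always minimal periods. We set
$\disk_r=\{|z|<r\}$ and $\disk=\disk_1$. A \emph{parabolic domain} is a
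periodic Fatou component in the basin of a parabolic cycle.}

\section{Proof of Theorem B}\label{s:B}

\subsection{Periodic rays}
Let $f$ be monic of degree $d$, with connected Julia set, and let $\ta$
have period $p$. We use three classical facts.

\begin{itemize}
\item[(R1)] The ray $R_f(\ta)$ lands, and either $|\la_\ta(f)|>1$ or
$\la_\ta(f)=1$. At each repelling periodic point, a finite non-empty
set of rays lands, and these rays are periodic \cite[\S 18]{Mil06}.
\item[(R2)] If $R_f(\ta)$ lands at a repelling point $x$ and $g$ is
close to $f$, then $R_g(\ta)$ lands at the analytic continuation of $x$
\cite[Lemma B.1]{GM93}.
\item[(R3)] If $|\la_\ta(f)|>1$, then some logarithm $\ell$ of
$\la_\ta(f)$ satisfies $|\ell-p\log d|\le p\log d$. This is a case of
the Yoccoz inequality \cite{Hub93}.
\end{itemize}

The next proof uses these facts in the same way as the proof of
\cite[Theorem A]{BOPT14}.

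\begin{lem}\label{l:cont}
The function $\la_\ta$ is continuous on $\ol\Hc$.
\end{lem}

\begin{proof}
It is enough to show that $\la_\ta(f_n)\to\la_\ta(f)$ whenever
$f_n\in\Hc$ and $f_n\to f$. If $|\la_\ta(f)|>1$, this follows from
(R2). Suppose that $\la_\ta(f)=1$. Pass to any subsequence along which
the landing points $x_n$ of $R_{f_n}(\ta)$ converge to a point $x$.
Then $f^{\circ p}(x)=x$, and $\la_\ta(f_n)\to\mu=(f^{\circ p})'(x)$,
where $|\mu|\ge 1$.

If $|\mu|>1$, then a periodic ray $R_f(\ta')$ with $\ta'\ne\ta$ lands
at $x$. For large $n$, the point $x_n$ is the only fixed point of
$f_n^{\circ p}$ near $x$. By (R2), both $R_{f_n}(\ta)$ and
$R_{f_n}(\ta')$ land at $x_n$. This is impossible as $J(f_n)$ is a
Jordan curve. Hence $|\mu|=1$, and then (R3) gives $\mu=1$.
\end{proof}

\begin{lem}\label{l:rot}
Let $f_n\to f$, where $f_n\in\Hc$. If the landing points of the rays
$R_{f_n}(\ta)$ converge to a parabolic fixed point $\al$ of $f$, then
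$\ta$ is rotational.
\end{lem}

\begin{proof}
Let $\Gamma_n$ be the union of the $p$ rays in the cycle of
$R_{f_n}(\ta)$. We start with a known property of limits of rays
(cf.\ \cite{PZ}): if $z_n\in\Gamma_n$ and $z_n\to z\in J(f)$ along a
subsequence, then $f^{\circ p}(z)=z$. Indeed, repelling cycles are
dense in $J(f)$ and persist under perturbation, so the distance from
$z_n$ to $K(f_n)$ tends to $0$. The hyperbolic distance from $z_n$ to
$f_n^{\circ p}(z_n)$ in $\C\sm K(f_n)$ equals $p\log d$. Since the
continua $K(f_n)$ have capacity $1$, the Koebe theorem implies that
$f_n^{\circ p}(z_n)-z_n\to 0$.

The points of $f^{-1}(\al)\sm\{\al\}$ lie in $J(f)$ and are not
periodic. Therefore this set has a neighborhood $W$ disjoint from
$\Gamma_n$ for all large $n$. Choose a small closed round disk $N$
centered at $\al$ so that, for large $n$, the map $f_n$ is univalent
near $N$, and $f_n^{-1}(f_n(N))\subset N\cup W$. Then a point of
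$\Gamma_n$ belongs to $N$ if and only if its image belongs to $f_n(N)$.

For large $n$, all $p$ rays land in the interior of $N$. Follow each
ray from infinity to its first point in $N$. These $p$ points are
ordered on $\bd(N)$ as the arguments of the rays are ordered on
$\R/\Z$. The same is true for the first points of the rays in $f_n(N)$.
By the previous paragraph, $f_n$ takes the former points to the latter
ones. Since $f_n:\bd(N)\to\bd(f_n(N))$ is an orientation preserving
homeomorphism, $\si_d$ preserves the cyclic order on the orbit of
$\ta$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Continuity is Lemma~\ref{l:cont}. Let $\ta$ be non-rotational, and
suppose that no $M_\ta$ works. By continuity, there are $f_n\in\Hc$
with $\Re\,(\la_\ta(f_n)-1)^{-1}\to+\infty$. We may assume that the
$f_n$ are centered, that $f_n\to f$, and that the landing points $x_n$
of $R_{f_n}(\ta)$ converge to a point $x$. Then $x$ is a fixed point of
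$f^{\circ p}$ with multiplier $1$. By Lemma~\ref{l:rot}, we have
$f(x)\ne x$.

Take a closed disk $N$ centered at $x$ and containing no other fixed
points of $f^{\circ p}$. For large $n$, it contains no fixed points of
$f_n$. The only non-repelling periodic point of $f_n$ is fixed, so all
fixed points of $f_n^{\circ p}$ in $N$ are repelling. Their multipliers
$\mu$ satisfy the holomorphic index formula
$$
\sum\frac1{\mu-1}=\frac1{2\pi i}\int_{\bd(N)}
\frac{dz}{f_n^{\circ p}(z)-z}.
$$
The right-hand side has a finite limit. On the left, there are at most
$d^p$ terms, each with real part greater than $-1/2$, and the real part
of the term corresponding to $x_n$ tends to $+\infty$. This is a
contradiction.
\end{proof}

The assumption on $\ta$ cannot be dropped: for $0<a<1$, the fixed rays
of $az+z^d$ land at points with multiplier $d-(d-1)a$.

\subsection{The classes $u_q$}\label{ss:u}
For a prime $q\ge 5$, let $\Theta_q$ be the set of all non-rotational
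angles of period $q$ under $\si_d$. Take a real $\rho>1$ so close to
$1$ that $\rho\in\Oc_\ta$ for all $\ta\in\Theta_q$, and set
$$
\Delta_{q,\rho}(f)=\prod_{\ta\in\Theta_q}(\la_\ta(f)-\rho).
$$
An affine conjugacy between monic polynomials shifts all external
angles by a multiple of $1/(d-1)$. Such a shift commutes with $\si_d$
and permutes $\Theta_q$. Hence, by Theorem B, we obtain a continuous
map $\Delta_{q,\rho}:\ol\phd_d\to\C\sm\{0\}$. The allowed values of
$\rho$ form an interval, so the homotopy class of this map does not
depend on $\rho$. Define $u_q$ as the pullback of the standard
generator of $H^1(\C\sm\{0\};\Z)$.

\section{Parabolic domains with two critical points}\label{s:family}

From now on, $D$, $k$ and $p_1,\dots,p_k$ are as in Theorem C. Let
$\Fc$ be the space of monic degree $d$ polynomials divisible by $z^D$.
Those with connected Julia sets form a compact subset of $\Fc$. For
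$f\in\Fc$, let $B(f)$ be the immediate basin of $0$.

\subsection{Fatou coordinates}\label{ss:fatou}
Here we collect standard facts, see \cite[\S 10]{Mil06} and
\cite{Shi00,BE02}. Let $y$ be a \emph{double} fixed point of a
polynomial $G$, i.e., a zero of $G(z)-z$ of order exactly two. Let $U$
be its parabolic domain. The attracting Fatou coordinate $\Phi$ is
defined on the whole basin of $y$, up to an additive constant, and
satisfies $\Phi\circ G=\Phi+1$. The critical values of $\Phi:U\to\C$
are the numbers $\Phi(c)-n$, where $n\ge 0$ and $c$ is a critical point
of $G|_U$. Over the complement of these values, $\Phi|_U$ is a
covering. We write $\Psi$ for the inverse branch of $\Phi$ which maps a
right half-plane onto an attracting petal. The inverse of the repelling
Fatou coordinate extends to an entire function $\Xi$ with
$G(\Xi(w))=\Xi(w+1)$.

Suppose that $G$ and $y$ vary continuously and $y$ remains double. Then
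the petals can be chosen to vary continuously, and compact subsets of
the basin stay in the basin under small perturbations. The function
$\Phi$, normalized at a marked point of the basin, varies continuously,
and it varies holomorphically in holomorphic families. The same holds
for each petal of a multiple fixed point of any constant multiplicity.

We also use the fact that attracting and parabolic Fatou components of
polynomials are Jordan domains if they are bounded \cite{RY22}.

\begin{dfn}[Polynomials of type $\tau$]\label{d:type}
For $\tau\in\Hp$, let $\Omega(\tau)$ be the complement in $\C$ of the
two slits $(-\infty,0]$ and $\tau+(-\infty,0]$. Now let
$\tau\in\Hp^k$. A polynomial $f\in\Fc$ is \emph{of type $\tau$} if
there is a conformal isomorphism $\chi:\disk\to B(f)$ with
$f(\chi(w))=\chi(w^D)$, and the following holds for each $j$ and
$G_j=f^{\circ p_j}$.
\begin{itemize}
\item[(T1)] For some angle $t_j$ of period $p_j$ under $\si_D$, the
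point $y_j=\chi(e^{2\pi it_j})$ is a double fixed point of $G_j$.
\item[(T2)] The parabolic domain $U_j$ of $y_j$ contains critical
points $c'_j$, $c''_j$ of $f$, and the Fatou coordinate $\Phi_j$ can be
normalized so that $\Phi_j(c'_j)=0$ and $\Phi_j(c''_j)=\tau_j$.
\item[(T3)] The continuation of the inverse branch $\Psi_j$ to
$\Omega(\tau_j)$ tends to $c'_j$ at $0$ and to $c''_j$ at $\tau_j$.
\item[(T4)] As $n\to+\infty$, the functions $\Psi_j(w-n)$ converge
locally uniformly in the strip $0<\Im w<\Im\tau_j$ to a repelling fixed
point $\be_j$ of $G_j$. A ray $R_f(\ta_j)$ with $\ta_j\in\Theta_{p_j}$
lands at $\be_j$.
\end{itemize}
\end{dfn}

Here $\chi$ is extended to a homeomorphism of the closures, so $y_j$
has period $p_j$. The points $0$, $c'_j$, $c''_j$ account for all $d-1$
critical points. Hence $\Omega(\tau_j)$ is a simply connected domain
free of critical values of $\Phi_j|_{U_j}$. Thus the continuation in
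(T3) exists, is univalent, and satisfies $G_j(\Psi_j(w))=\Psi_j(w+1)$.

\subsection{A polynomial with double critical points}
We will repeatedly \emph{straighten} quasiregular maps \cite{Shi87}.
Suppose that a proper quasiregular map of $\C$ of degree $d$ is
holomorphic outside a compact set, which every orbit visits at most
once. Then it is conjugate to a polynomial by a quasiconformal map, and
this map is conformal on every open set whose forward orbit avoids the
compact set.

The angle $t=(D+1)/(D^p-1)$ has the periodic base $D$ expansion
$0\dots011$ of length $p$. For $p\ge 5$, its images
$t^{(i)}=\si_D^{\circ i}(t)$ are ordered as
$$
t^{(0)}<t^{(1)}<\dots<t^{(p-3)}<t^{(p-1)}<t^{(p-2)}.
$$
So $t$ is non-rotational under $\si_D$. Let $t_j$ be this angle for
$p=p_j$. Maps like the one in the next lemma are obtained by other
means in \cite{Luo21}; we give a direct construction.

\begin{lem}\label{l:base}
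After replacing each $t_j$ with a suitable angle from its cycle, there
are $g\in\Fc$ and $\chi:\disk\to B(g)$ as in Definition~\ref{d:type}
such that {\rm (T1)} holds, and each $U_j$ contains a critical point
$c_j$ of $g$ of local degree $3$.
\end{lem}

\begin{proof}
Fix $r\in(0,1)$. Cut the $w$-plane along the half-lines
$[r,\infty)e^{2\pi it_j}$, and map it by $w\mapsto w^D$. Into each cut,
insert consecutively two copies of the target plane cut along the image
of this half-line. We obtain a branched covering of $\C$ by a plane. It
has degree $D+2k=d$, local degree $D$ at $0$, and local degree $3$ at
the tips of the cuts. In a uniformizing coordinate, it is a polynomial
$S$. By construction, there is an embedding $\vp:\ol\disk_r\to\C$,
conformal in $\disk_r$, such that $S(\vp(w))=w^D$, and the points
$\vp(re^{2\pi it_j})$ are critical for $S$. The boundary of
$\vp(\disk_r)$ is piecewise analytic with corners of angle $\pi/3$;
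hence it is a quasicircle.

Take $r'\in(r^D,r)$. The disk $\disk_{r'}$ contains all critical values
of $S$, so $S^{-1}(\disk_{r'})$ is a Jordan domain with analytic
boundary. Extend $\vp$ to a quasiconformal homeomorphism of $\C$ which
maps $\C\sm\ol\disk$ conformally onto $\C\sm S^{-1}(\ol\disk_{r'})$.
The map $S\circ\vp$ is holomorphic outside $\ol\disk\sm\disk_r$ and
takes $\ol\disk$ into $\disk_r$. Straightening gives
$g_r=\chi_r\circ S\circ\vp\circ\chi_r^{-1}\in\Fc\cap\Hc$. The map
$\chi_r$ is conformal in $\disk_r$, we have
$g_r(\chi_r(w))=\chi_r(w^D)$ on $\ol\disk_r$, and the non-zero critical
points of $g_r$ are $\chi_r(re^{2\pi it_j})$.

Let $r\to 1$ along a sequence such that $g_r\to g$, and $\chi_r\to\chi$
locally uniformly in $\disk$. If $b_r$ is the coefficient of $z^D$ in
$g_r$, then $b_r\chi_r'(0)^{D-1}=1$. As the $b_r$ are bounded, $\chi$
is non-constant, hence univalent. Clearly, $g(\chi(w))=\chi(w^D)$ and
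$\chi(\disk)\subset B(g)$. A boundary point of $\chi(\disk)$ in $B(g)$
would have a neighborhood mapped into $\chi(\disk_{1/2})$ by an iterate
of $g$. This is impossible, since the neighborhood contains points
$\chi(w)$ with $|w|$ arbitrarily close to $1$. Thus $\chi(\disk)=B(g)$.

Fix $j$, and set $m=D^{p_j}$ and $\ga_r(s)=\chi_r(se^{2\pi it_j})$ for
$0\le s\le r$. By the Snail Lemma \cite[\S 16]{Mil06}, the point $y_j$
is repelling or has multiplier $1$. Suppose that it is repelling. There
is a small disk $N$ around $y_j$ such that, for $r$ close to $1$, the
map $g_r^{\circ p_j}$ has an inverse branch $h_r:N\to N$. Fix $a<1$
close to $1$. For $r$ sufficiently close to $1$, we have
$\ga_r([a,a^{1/m}])\subset N$ and $h_r(\ga_r(a))=\ga_r(a^{1/m})$. By
uniqueness of path lifting, $h_r(\ga_r(s))=\ga_r(s^{1/m})$ for
$a\le s\le r^m$. Then $h_r(N)$ contains the critical point $\ga_r(r)$,
a contradiction.

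So $y_1,\dots,y_k$ belong to $k$ distinct cycles of multiplier $1$.
Every cycle of parabolic domains contains a critical point, and $g$ has
at most $k$ distinct non-zero critical points. Hence each $y_j$ is
double, and the $k$ limits of the points $\chi_r(re^{2\pi it_j})$ lie
in the $k$ cycles of parabolic domains, one in each. Move $t_j$ along
its cycle so that $U_j$ contains the critical point.
\end{proof}

\begin{lem}\label{l:arc}
Let $g$ be as in Lemma~\ref{l:base}, and let $\Phi_j(c_j)=0$. There is
an open arc $\ga_j\subset U_j$ through $c_j$, which $G_j$ maps
homeomorphically onto itself, and $\Phi_j$ maps homeomorphically onto
$\R$. It joins a repelling fixed point $\be_j$ of $G_j$ to $y_j$, and a
ray $R_g(\ta_j)$ with $\ta_j\in\Theta_{p_j}$ lands at $\be_j$.
\end{lem}

\begin{proof}
We omit the index $j$. Uniformize $U$ by $\disk$, sending $c$ to $0$
and $y$ to $1$. Then $G$ becomes a Blaschke product $b$, which is a
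M\"obius function of $z^3$. In a parabolic domain, the hyperbolic
distance between consecutive points of an orbit tends to zero. Hence
$1$ is a triple fixed point of $b$. This determines $b$:
$$
b(z)=\frac{2z^3+1}{z^3+2},\qquad b(z)-z=\frac{(1-z)^3(1+z)}{z^3+2}.
$$
The map $b$ is an increasing homeomorphism of $(-1,1)$, and its Fatou
coordinate is real on this interval by symmetry. Let $\ga$ correspond
to $(-1,1)$, and let $\be\ne y$ correspond to $-1$.

No Jordan curve in $K(g)$ meets two distinct Fatou components, because
the domain bounded by it lies in a single Fatou component. It follows
that $\be\notin\ol{B(g)}$. All critical points of $g$ are attracted to
$0$ or to the parabolic cycles in $\bd(B(g))$; therefore, all other
cycles are repelling, including that of $\be$. For $0\le i<p$, let
$I_i$ be the union of $g^{\circ i}(\ol\ga)$ and the closed internal ray
of argument $\si_D^{\circ i}(t)$. By the same remark on Jordan curves,
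the $I_i$ are arcs meeting only at $0$.

Near $\be$, the map $G$ is an orientation preserving homeomorphism
which preserves $\ga$ and permutes the finitely many rays landing at
$\be$. So it fixes each of these rays. Let $R_g(\ta)$ be one of them.
The sets $I_i\cup R_g(\si_d^{\circ i}(\ta))$ are arcs from $0$ to
infinity meeting only at $0$. Thus the angles $\si_d^{\circ i}(\ta)$,
$0\le i<p$, are distinct and have the same cyclic order as the angles
$\si_D^{\circ i}(t)$. Hence $\ta\in\Theta_p$.
\end{proof}

\subsection{Splitting the critical points}
We now split each $c_j$ into two critical points and move them apart.
The second step is the usual deformation of the \emph{Fatou vector},
cf.\ \cite{KN04,Muk14}.

\begin{prop}\label{p:family}
There is a holomorphic family $f_\tau\in\Fc$, $\tau\in\Hp^k$, such that
$f_\tau$ is of type $\tau$. Moreover,
$f_\tau=\vp_\tau\circ f_*\circ\vp_\tau^{-1}$ for a fixed polynomial
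$f_*$, where the quasiconformal maps $\vp_\tau$ depend holomorphically
on $\tau$ and take each external ray to the ray with the same argument.
\end{prop}

\begin{proof}
Start with the polynomial $g$ of Lemma~\ref{l:base}. We perform the
following operation for every $j$, omitting the index. Choose a
coordinate $\zeta$ near $c$, real on $\ga$, such that $\Phi=\zeta^3$.
Let $W=\{|\zeta|\le a\}$ with $a$ small; in particular, $a^3<1/2$. Then
$W$ is disjoint from all its forward images, and $g=h(\zeta^3)$ on $W$
with $h$ univalent. Let $\eta$ be a smooth real function equal to $1$
on $[0,a/2]$ and to $0$ near $a$. For a small $s>0$, the same for all
$j$, replace $g$ on $W$ with $h\circ\kappa$, where
$$
\kappa(\zeta)=\zeta^3+3s^2\zeta\,\eta(|\zeta|).
$$
The map $\kappa$ is quasiregular, has the same image as $\zeta^3$, and
increases on the real diameter. Its critical points are $\pm is$, and
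it maps the segment $[-is,is]$ homeomorphically onto $[-2is^3,2is^3]$.

Every orbit of the modified map visits the union of the disks $W$ at
most once. Straighten it by a map fixing $0$ and tangent to the
identity at infinity. We get $f_*\in\Fc$, and we use the straightening
to identify the two dynamical planes. It is conformal on the basins of
$0$ and $\infty$ and on small attracting petals. The multiplicity of a
fixed point and the property of being repelling are topological
invariants. So (T1) holds, and $\be$ is still a repelling point at
which the ray of argument $\ta$ lands.

The Fatou coordinate of $f_*$ which agrees with $\Phi$ on a small petal
equals $\kappa$ on $W$. It maps the invariant arc $\ga$
homeomorphically onto $\R$. Hence its inverse branch $\Psi$ maps $\R$
onto $\ga$, and maps $(-2is^3,2is^3)$ onto the segment $(-is,is)$ of
$W$. Add $2is^3$ to the Fatou coordinate, and set $v_0=4s^3$. Then (T2)
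and (T3) hold with $\tau_j=iv_0$. The convergence in (T4) holds on the
middle line of the strip, and therefore in the whole strip by the
Vitali theorem. Thus $f_*$ is of type $(iv_0,\dots,iv_0)$.

For $\tau_j\in\Hp$, consider the quasiconformal map
$$
\psi_{\tau_j}(x+iv)=
\begin{cases}
x+iv, & v\le 0,\\
x+\tau_jv/v_0, & 0\le v\le v_0,\\
x+\tau_j+i(v-v_0), & v\ge v_0.
\end{cases}
$$
It commutes with real translations, takes $\Omega(iv_0)$ onto
$\Omega(\tau_j)$, and its Beltrami coefficient is holomorphic in
$\tau_j$. Pull this coefficient back to $U_j$ by $\Phi_j$, and then to
all iterated preimages of $U_j$ by $f_*$. Do so for all $j$, and extend
by zero. We obtain an $f_*$-invariant Beltrami form depending
holomorphically on $\tau$. Let $\vp_\tau$ be its integrating map which
fixes $0$ and is tangent to the identity at infinity. The polynomial
$f_\tau=\vp_\tau\circ f_*\circ\vp_\tau^{-1}$ belongs to $\Fc$, and its
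roots are holomorphic in $\tau$. Its Fatou coordinates are
$\psi_{\tau_j}\circ\Phi_j\circ\vp_\tau^{-1}$. As $\vp_\tau$ is
conformal on the basins of $0$ and $\infty$, properties (T1)--(T4) pass
from $f_*$ to $f_\tau$.
\end{proof}

\section{Proof of the first part of Theorem C}\label{s:C1}

\subsection{Large imaginary parts}

\begin{lem}\label{l:large}
If $\Im\tau_j$ is sufficiently large, then
$\la_{\ta_j}(f_\tau)\in\Oc_{\ta_j}$. In particular,
$[f_\tau]\notin\ol\phd_d$.
\end{lem}

\begin{proof}
We use the length--area argument behind the Yoccoz inequality. Set
$\la=\la_{\ta_j}(f_\tau)$, and let $\xi$ be a linearizing coordinate of
$G_j$ at $\be_j$. By (T4), the expression $\la^n\xi(\Psi_j(w-n))$ with
large $n$ defines a univalent function without zeros on the strip
$0<\Im w<\Im\tau_j$. Write it as $e^{H(w)}$. Then $H(w+1)=H(w)+\ell$,
where $e^\ell=\la$. The map $H$ embeds the quotient of the strip by
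$\Z$ into the torus $\C/(\ell\Z+2\pi i\Z)$ of area $2\pi\Re\ell$. Every
horizontal circle goes to a curve of length at least $|\ell|$. By the
Cauchy--Schwarz inequality, $|\ell|^2\Im\tau_j\le 2\pi\Re\ell$, i.e.,
$$
\Re\frac1\ell\ge\frac{\Im\tau_j}{2\pi}.
$$
As $\Im\tau_j\to\infty$, we get $\ell\to 0$, and the real part of
$1/(\la-1)=1/\ell-1/2+O(\ell)$ tends to $+\infty$. The last claim
follows from Theorem B.
\end{proof}

\subsection{Small imaginary parts}
We need the basic theorem on parabolic implosion. The notation is that
of Subsection~\ref{ss:fatou}.

\begin{thm}[\cite{Lav89,Dou94,Shi00}]\label{t:lav}
Given $\Phi$, the repelling Fatou coordinate can be normalized so that
the following holds for every $\om\in\C$. Let holomorphic maps $G_n$
converge to $G$ uniformly on a neighborhood of $K(G)$, with
$$
G_n(y)=y,\qquad G_n'(y)=\exp\frac{2\pi i}{n-\om}.
$$
Set $L_\om(z)=\Xi(\Phi(z)+\om)$. If $X\subset U$ is compact and
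$L_\om(X)\subset K(G)$, then the iterates $G_n^{\circ n}$ are defined
on $X$ for large $n$ and converge to $L_\om$ uniformly on $X$.
\end{thm}

\begin{lem}\label{l:fit}
Let $f$ be of type $\tau$, and suppose that
$\Im\tau_j<\pi/(p_j\log D)$. Then there are $\om_j\in\C$ and a
continuum $X_j\subset U_j$ such that $L_{\om_j}(X_j)\subset B(f)$, and
the interior of $X_j$ contains $c'_j$, $c''_j$ and $G_j(c'_j)$.
\end{lem}

\begin{proof}
We omit the index $j$. For $\Re w<0$, set
$z(w)=\chi(e^{2\pi it+w})$, so that $G(z(w))=z(D^pw)$. The points
$z(D^{-pn}w)$ converge to $y$ locally uniformly in $w$. They are not in
the basin of $y$, so they eventually lie in the repelling petal. Let
$\Lambda(w)$ be $n$ plus the repelling Fatou coordinate of
$z(D^{-pn}w)$, for large $n$. Then $\Lambda$ is univalent on the left
half-plane, and
$$
\Lambda(D^pw)=\Lambda(w)+1,\qquad \Xi(\Lambda(w))=z(w)\in B(f).
$$
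The image $\wt A$ of $\Lambda$ projects onto an essential annulus
$A\subset\C/\Z$ of modulus $\pi/(p\log D)$.

We claim that $A$ meets $A+\tau$. Otherwise one of these two essential
annuli lies above the other. The relation of lying above is transitive
and translation invariant, so all annuli $A+n\tau$, $n\in\Z$, are
pairwise disjoint. Hence $A$ embeds into $\C/(\Z+\tau\Z)$, and its area
is at most $\Im\tau$. All essential loops in $A$ have length at least
$1$, so the modulus of $A$ does not exceed its area. This contradicts
the assumption on $\tau$.

Thus there is $\om$ such that $\om$ and $\om+\tau$ lie in $\wt A$. Both
points belong to the image under $\Lambda$ of a sector
$|\arg(-w)|<\pi/2-\eps$. Translate this image by $-\om$, and call the
result $E$. The set $E$ is a strip bounded by two disjoint
$\Z$-invariant simple curves. It contains $V=\{0,\tau\}+\Z$, and $V$
contains all critical values of $\Phi|_U$. The inclusion of $E\sm V$
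into $\C\sm V$ is a homotopy equivalence, and
$\Phi:U\sm\Phi^{-1}(V)\to\C\sm V$ is a covering with connected total
space. Therefore, the preimage of $E\sm V$ in $U$ is connected, and so
is the open set $U\cap\Phi^{-1}(E)$. The latter contains $c'$, $c''$,
$G(c')$, and $L_\om$ maps it into $\Xi(\wt A)\subset B(f)$. Choose $X$
in this set.
\end{proof}

To open all $k$ parabolic cycles at once, we perturb $f$ as a
polynomial-like map, an idea which goes back to Douady and Hubbard
\cite{DH85}.

\begin{prop}\label{p:small}
If $f$ is of type $\tau$, and $\Im\tau_j<\pi/(p_j\log D)$ for all $j$,
then $f\in\ol\Hc$.
\end{prop}

\begin{proof}
Take $\om_j$ and $X_j$ from Lemma~\ref{l:fit}. Let $S_j$ be a
polynomial divisible by $z^D$ and vanishing at all points of the $k$
parabolic cycles. We require that $S_j'(y_j)=f'(y_j)$, and that $S_j'$
vanishes at all other points of these cycles. Take $R$ so large that
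$|f(z)|\ge 3|z|$ and $f'(z)\ne 0$ for $|z|\ge R$. Let $\eta$ be a
smooth function equal to $1$ on $\disk_R$ and to $0$ outside
$\disk_{2R}$. Set
$$
F_n=f+\eta\sum_{j=1}^k\eps_{j,n}S_j,\qquad
\eps_{j,n}=\exp\frac{2\pi i}{n-\om_j}-1.
$$
The cycle of $y_j$ is a cycle of $F_n$ with multiplier $1+\eps_{j,n}$.
For large $n$, the map $F_n$ is quasiregular of degree $d$. It is
holomorphic outside the annulus $R\le|z|\le 2R$, which each orbit
visits at most once, and its dilatation tends to $1$. Straightening
gives monic polynomials $f_n$ conjugate to $F_n$ and converging to $f$.

Let us show that $f_n\in\Hc$ for large $n$. Any compact subset of
$B(f)$ is attracted to $0$ by $F_n$ if $n$ is large. By
Theorem~\ref{t:lav} applied to $F_n^{\circ p_j}$, so is $X_j$. Being
connected, $X_j$ lies in one component of the basin of $0$ for $F_n$.
This component is periodic, because $X_j$ contains both $c'_j$ and
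$F_n^{\circ p_j}(c'_j)$. Hence it is the immediate basin. Finally,
$X_j$ contains the two critical points of $F_n$ close to $c'_j$ and
$c''_j$. So all critical points of $F_n$ are in the immediate basin of
$0$.
\end{proof}

Since $f_\tau$ is continuous in $\tau$, Proposition~\ref{p:small} gives
$f_\tau\in\ol\Hc$ under the non-strict inequalities as well. The maps
$f_\tau$ are not hyperbolic, so these classes lie in $\bd(\phd_d)$.
Together with Lemma~\ref{l:large}, this proves the first part of
Theorem C.

\section{Proof of the second part of Theorem C}\label{s:C2}

Fix $\da>0$ and $\tau\in\wh\Pi_\da^k$, and set
$I=\{j\mid\tau_j=\infty\}$. Let $\Ec$ be the set of all limits of
sequences $f_{\tau^n}$, where $\tau^n\in\Pi_\da^k$ and $\tau^n\to\tau$.
The family is bounded, and $\tau$ has arbitrarily small neighborhoods
whose intersections with $\Pi_\da^k$ are connected. Hence $\Ec$ is
non-empty, compact and connected. It is enough to prove that $\Ec$ is a
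single point.

\subsection{Limit polynomials}
Let $f_n=f_{\tau^n}\to f\in\Ec$. We may assume that the marked points
$y_{j,n}$, $c'_{j,n}$, $c''_{j,n}$ of $f_n$ converge to points $y_j$,
$c'_j$, $c''_j$. Then $y_j$ is a multiple fixed point of
$G_j=f^{\circ p_j}$. Let $\nu_j$ be the number of cycles of parabolic
domains attracted to the orbit of $y_j$.

\begin{lem}\label{l:nu}
These domains have period $p_j$. If $\nu_j=1$, then $y_j$ has period
$p_j$ and is a double fixed point of $G_j$. Moreover, in that case the
basin of $y_j$ under $G_j$ contains $c'_j$ or $c''_j$.
\end{lem}

\begin{proof}
The period of $y_j$ is $p_j$ or $1$. In the first case, the domains
have period $p_j$, and the multiplicity of $y_j$ is $\nu_j+1$. In the
second case, a whole cycle of period $p_j$ converges to $y_j$. Then
$f'(y_j)\ne 1$. Indeed, otherwise $y_j$ would have the same
multiplicity for $f$ and for $G_j$, and all fixed points of
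$f_n^{\circ p_j}$ near $y_j$ would be fixed by $f_n$. So $f'(y_j)$ is a
primitive $p_j$-th root of unity, the domains have period $p_j$, and
the multiplicity of $y_j$ for $G_j$ is $\nu_jp_j+1$. Since $p_j$ double
points converge to $y_j$, this number is at least $2p_j$, and
$\nu_j\ge 2$.

If $\nu_j=1$, then some critical point of $f$ is attracted to the cycle
of $y_j$, and this persists for $f_n$ by Subsection~\ref{ss:fatou}. The
only critical points of $f_n$ attracted to the cycle of $y_{j,n}$ are
$c'_{j,n}$ and $c''_{j,n}$, and their orbits under $f_n^{\circ p_j}$
converge to $y_{j,n}$. The last claim follows.
\end{proof}

\begin{lem}\label{l:degenerate}
If $j\in I$, then $\nu_j\ge 2$.
\end{lem}

\begin{proof}
Suppose that $\nu_j=1$, and omit the index $j$. By Lemma~\ref{l:nu},
the point $y$ is double. Assume first that its basin contains $c'$.
Then the Fatou coordinates $\Phi_n$ of $f_n$, which vanish at $c'_n$,
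converge to a Fatou coordinate $\Phi$ of $f$. There is a constant $C$
such that, for all large $n$, the branch $\Psi_n$ is defined on
$\Re w>C$ and maps this half-plane to a petal free of critical points.
By (T3), we have $\Re\tau^n\le C$. Since $\tau^n\to\infty$, the slits
$\tau^n+(-\infty,0]$ eventually leave every compact set. The maps
$\Psi_n$ are uniformly bounded, so they converge on $\C\sm(-\infty,0]$
to a bounded univalent continuation of $\Psi$.

Consider the curve $\Gamma(x)=\Psi(x+i\da/2)$, $x\in\R$. We have
$G(\Gamma(x))=\Gamma(x+1)$, and $\Gamma(x)\to y$ as $x\to+\infty$. The
image of $\Psi$ has finite area, so $\Gamma'(x)\to 0$ as
$x\to-\infty$. Thus all accumulation points of $\Gamma$ at $-\infty$
are fixed by $G$, and $\Gamma$ has a limit at $-\infty$. By the
Lindel\"of theorem, a bounded holomorphic function on $\Hp$ has at most
one asymptotic value at infinity. Hence this limit is $y$ too.

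We now argue as in the proof of the stability of rays landing at a
parabolic point in \cite{BOPT14}. For $x_0$ sufficiently negative, the
arc $\Gamma([x_0-1,x_0])$ lies in a small repelling petal at $y$. For
large $n$, the corresponding arc of $\Gamma_n(x)=\Psi_n(x+i\da/2)$ lies
in the repelling petal at $y_n$. The rest of $\Gamma_n((-\infty,x_0])$
is obtained from this arc by iterating the local inverse of
$f_n^{\circ p}$, which maps the petal into itself. So
$\Gamma_n(x)\to y_n$ as $x\to-\infty$. This contradicts (T4), as
$0<\da/2<\Im\tau^n$.

If the basin of $y$ contains $c''$, normalize $\Phi_n$ to vanish at
$c''_n$. The tips of the slits become $0$ and $-\tau^n$, and the same
proof applies with the lower half-plane and the line $\R-i\da/2$.
\end{proof}

\begin{lem}\label{l:limit}
The polynomial $f$ has $2k$ distinct non-zero critical points and
exactly $k+|I|$ cycles of parabolic domains, as follows.
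\begin{enumerate}
\item For $j\in I$, there are two cycles of period $p_j$. Each of them
attracts exactly one critical point.
\item For $j\notin I$, there is one cycle of period $p_j$. It attracts
exactly two critical points, $c'_j$ and $c''_j$. The point $y_j$ has
period $p_j$, is double, and $\Phi_j(c''_j)-\Phi_j(c'_j)=\tau_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j\notin I$. By (T3), the points $G_j(c'_j)$ and $G_j(c''_j)$ are
the limits of $\Psi_{j,n}(1)$ and $\Psi_{j,n}(\tau^n_j+1)$. Any limit
of the maps $\Psi_{j,n}$ on $\Omega(\tau_j)$ takes values in $K(f)$ and
is either constant or open. So $G_j(c'_j)$ and $G_j(c''_j)$ coincide or
lie in the same Fatou component.

Each cycle of parabolic domains contains a critical point. By the
above, there are at most $(k-|I|)+2|I|=k+|I|$ such cycles. By
Lemmas~\ref{l:nu} and~\ref{l:degenerate}, there are at least
$\sum\nu_j\ge k+|I|$ of them. Hence equality holds everywhere, and the
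cycles are in one-to-one correspondence with the $k-|I|$ pairs and the
$2|I|$ remaining critical points. For $j\notin I$, we get $\nu_j=1$. By
Lemma~\ref{l:nu}, the basin of $y_j$ contains one of the points $c'_j$,
$c''_j$, and therefore both. The formula for $\tau_j$ follows from the
convergence of Fatou coordinates; it implies that $c'_j\ne c''_j$.
\end{proof}

\subsection{Uniqueness of the limit}
Set $m=p_1\cdots p_k$. The subsets of $\Fc$ on which $f^{\circ m}$ has
a given number of distinct fixed points are constructible. So we can
partition $\Fc$ into finitely many locally closed complex submanifolds,
on each of which this number is constant.

\begin{lem}\label{l:discrete}
If $Y$ is one of these submanifolds, then $\Ec\cap Y$ is discrete.
\end{lem}

\begin{proof}
Let $f\in\Ec\cap Y$. On a neighborhood of $f$ in $Y$, the fixed points
of the $m$-th iterate move holomorphically and keep their
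multiplicities. The $2k$ simple critical points also move
holomorphically, and they stay in their parabolic basins. The equations
$\Phi_j(c''_j)-\Phi_j(c'_j)=\tau_j$, $j\notin I$, define an analytic
subset $Z$ of this neighborhood. By Lemma~\ref{l:limit}, the set $Z$
contains all points of $\Ec\cap Y$ close to $f$. If $f$ is not isolated
in $Z$, then there is a non-constant holomorphic family $g_s\in Z$,
defined for small $s\in\C$, with $g_0=f$.

Consider a cycle of parabolic domains of $g_s$, of period $p$. Extend
its Fatou coordinate $\Phi_s$ to all iterated preimages of these
domains so that $\Phi_s\circ g_s=\Phi_s+1/p$, and normalize it to
vanish at one of the critical points. By Lemma~\ref{l:limit} and the
definition of $Z$, the values of $\Phi_s$ at the critical points of
$g_s$ do not depend on $s$. None of these points is mapped to another
one, since $\Im\tau_j>0$; so $\Phi_s$ is locally univalent at the
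critical values of $g_s$. On a petal, define a conformal conjugacy
$h_s$ between $f$ and $g_s$ by $\Phi_s\circ h_s=\Phi_0$, and extend it
by successive pullbacks, starting from $h_0=\mathrm{id}$. The relation
$\Phi_s\circ h_s=\Phi_0$ ensures that, at each step, critical values of
$f$ go to the corresponding critical values of $g_s$. Thus all
pullbacks exist. The basins of $0$ and $\infty$ contain no other
critical points, and there we define $h_s$ in the same way using
B\"ottcher coordinates.

We obtain a holomorphic motion $h_s$ of the Fatou set of $f$ by
conformal conjugacies. By the $\la$-lemma \cite{MSS83}, each $h_s$
extends to a quasiconformal homeomorphism of $\C$. All critical points
of $f$ lie in attracting or parabolic basins, so $J(f)$ has zero area
(see, e.g., \cite{McM00}). Hence $h_s$ is conformal. It fixes $0$ and
is tangent to the identity at infinity. Therefore $h_s=\mathrm{id}$ and
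$g_s=f$, a contradiction.
\end{proof}

By Lemma~\ref{l:discrete}, the connected set $\Ec$ is countable. So it
is a single point, and the proof of Theorem C is complete.

\section{Proof of Theorem A}\label{s:A}

Let $P=\{p_1,\dots,p_k\}$, let $D=d-2k\ge 2$, and take the family
$f_\tau$ constructed above. Choose $\da>0$ smaller than all numbers
$\pi/(p_j\log D)$. By Theorem C, the formula $T_P(\tau)=[f_\tau]$
defines a continuous map from the torus $\bd(\wh\Pi_\da)^k$ to the
closed set $\bd(\phd_d)$. Let $C_j$ be a circle in this torus along
which $\tau_j$ varies, while the other coordinates are fixed and
finite. Orient it as the boundary of $\wh\Pi_\da$.

\begin{lem}\label{l:wind}
The value of $T_P^*u_q$ on $C_j$ is positive if $q=p_j$, and is zero
for every other prime $q\ge 5$.
\end{lem}

\begin{proof}
Regard $f_\tau$ as a function of the single variable
$\tau=\tau_j\in\wh\Pi_\da$. Let $\ta\in\Theta_q$. By
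Proposition~\ref{p:family}, the landing point of $R_{f_\tau}(\ta)$ is
holomorphic in $\tau\in\Hp$, and so is $\la_\ta(f_\tau)$. As
$\tau\to\infty$ in $\Pi_\da$, the limit values of $\la_\ta(f_\tau)$
form a connected set of multipliers of fixed points of
$f_\infty^{\circ q}$. Hence there is only one limit value. Approaching
$\infty$ along $C_j$ and using Theorem B, we see that it equals
$\la_\ta(f_\infty)$. So $\la_\ta(f_\tau)$ is continuous on the closed
disk $\wh\Pi_\da$ and holomorphic inside. By the argument principle,
the value of $T_P^*u_q$ on $C_j$ is the number of zeros of
$\Delta_{q,\rho}(f_\tau)$ in this disk.

Suppose that $q\ne p_j$. The parabolic domains at a multiple fixed
point of $f_\tau^{\circ q}$ have period dividing $q$. By
Lemma~\ref{l:limit}, if $q\notin P$, then $f_\tau^{\circ q}$ has no
multiple fixed points for any $\tau\in\wh\Pi_\da$. If $q=p_i$ with
$i\ne j$, then it has exactly $q$ of them for every $\tau$, all double.
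In both cases, the multiplicities are constant over the compact set
$\wh\Pi_\da$. Therefore, the multipliers of the simple fixed points are
bounded away from $1$. For $\rho$ close enough to $1$, the function
$\Delta_{q,\rho}(f_\tau)$ has no zeros.

Suppose now that $q=p_j$. On $C_j$, the function $\la_{\ta_j}(f_\tau)$
omits the disk $\Oc_{\ta_j}$. So it takes all values from $\Oc_{\ta_j}$
the same number of times in $\wh\Pi_\da$. By Lemma~\ref{l:large}, this
number is positive. In particular, the value $\rho$ is taken, and
$\Delta_{q,\rho}(f_\tau)$ has a zero.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $e_1,\dots,e_k$ be the basis of the first cohomology of the torus
dual to $C_1,\dots,C_k$. By Lemma~\ref{l:wind}, we have
$T_P^*u_{p_j}=n_je_j$ with $n_j>0$, and $T_P^*u_q=0$ for $q\notin P$.
Hence the pullback of $\prod_{q\in Q}u_q$ is
$\pm n_1\cdots n_k\,e_1\cdots e_k\ne 0$ if $Q=P$, and is zero for every
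other $k$-element set $Q$. The classes $u_q$ are induced by maps to
$\C\sm\{0\}$, so this computation is valid in both \v Cech and singular
cohomology. Thus the pairing between the cup products and the images of
the fundamental classes of the tori is given by an infinite diagonal
matrix with non-zero diagonal entries. It follows that both families
are linearly independent.
\end{proof}

\begin{cor}\label{c:final}
Let $d\ge 4$. Then $\ol\phd_d$ is not a retract of $\Mc_d$. The set of
monic centered polynomials with classes in $\ol\phd_d$ is not
polynomially convex in $\C^{d-1}$.
\end{cor}

\begin{proof}
Take $k=1$, $P=\{5\}$, and conjugate each $f_\tau$ by the translation
which makes it centered. A retraction would extend $\Delta_{5,\rho}$ to
a continuous function without zeros on the monic centered connectedness
locus. This locus is cellular \cite{BrHu88,Lav89}, so the extension
would have a continuous logarithm. This contradicts Lemma~\ref{l:wind}.
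Finally, $\tau\mapsto f_\tau$ is an analytic disk whose boundary lies
in $\ol\Hc$, and which is not contained in $\ol\Hc$. The second claim
follows from the maximum principle.
\end{proof}

\end{document}
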